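\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,paralist}
\usepackage[hmargin=1.25in,vmargin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maintheoremprime}{Theorem}
\renewcommand{\themaintheoremprime}{\Alph{maintheoremprime}$'$}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\CC}{C}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\rk}{rk}
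\DeclareMathOperator{\ex}{ex}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\bH{\mathbb{H}}
\newcommand\cI{\mathcal{I}}
\newcommand\cB{\mathcal{B}}
\newcommand\cM{\mathcal{M}}
\newcommand\cT{\mathcal{T}}
\newcommand\fp{\mathfrak{p}}
\newcommand\lf{\mathrm{lf}}
\newcommand\hV{\widehat{V}}

\title{The cohomological dimension of partial Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the group of mapping classes of a closed genus $g$ surface that act trivially on a
$2k$-dimensional symplectic subspace of its first homology has virtual cohomological dimension $4g-5-k$.
This was conjectured by Bestvina, Bux, and Margalit.  The proof maps their complex of cycles to a Tits building.
\end{abstract}

\section{Introduction}

Fix $g \geq 2$, and write $\Mod_g$ for the mapping class group of a closed connected oriented surface $\Sigma_g$
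of genus $g$.  This group acts on $H = \HH_1(\Sigma_g;\Z)$, preserving the intersection form $\omega$.  The kernel
of the action is the {\em Torelli group} $\cI_g$, so there is an exact sequence
\[1 \longrightarrow \cI_g \longrightarrow \Mod_g \longrightarrow \Sp_{2g}(\Z) \longrightarrow 1.\]
Our reference for the basic facts about these groups is \cite{FarbMargalit}.

\paragraph{Cohomological dimension.}
The {\em cohomological dimension} $\cd(\Gamma)$ of a group $\Gamma$ is the supremum of the $i$ such that
$\HH^i(\Gamma;V) \neq 0$ for some $\Z[\Gamma]$-module $V$.  If $\Gamma$ has torsion-free subgroups of finite index,
then they all have the same cohomological dimension, which is denoted $\vcd(\Gamma)$.  Theorems of Harer \cite{Harer}
and of Bestvina--Bux--Margalit \cite{BBM} say respectively that
\[\vcd(\Mod_g) = 4g-5 \quad \text{and} \quad \cd(\cI_g) = 3g-5.\]
Fixing the homology of all $g$ handles thus lowers the dimension by $g$.

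\paragraph{Partial Torelli groups.}
For a subgroup $W \subset H$, the {\em partial Torelli group} $\cI_g(W)$ consists of the mapping classes that fix
every element of $W$.  See \cite{PutmanPartial} for more on these groups.  Bestvina--Bux--Margalit predicted that
the dimension drops by one for each handle whose homology is fixed.

\begin{conjecture}[{\cite[Conjecture 1.2]{BBM}}]
\label{conjecture:bbm}
Let $g \geq 2$ and $0 \leq k \leq g$.  If $W \subset H$ is a symplectic subspace of dimension $2k$, then
$\vcd(\cI_g(W)) = 4g-5-k$.
\end{conjecture}

The two theorems above are the cases $k=0$ and $k=g$.  The lower bound comes from a construction of Mess \cite{Mess},
and the difficulty lies in the upper bound.  The quotient $\cI_g(W)/\cI_g$ is $\Sp_{2g-2k}(\Z)$, whose vcd is
$(g-k)^2$ by Borel--Serre \cite{BorelSerre}.  Together these results give
\[4g-5-k \leq \vcd(\cI_g(W)) \leq \min\left(4g-5,\ 3g-5+(g-k)^2\right).\]
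This also settles $k=g-1$.  To our knowledge, every case with $1 \leq k \leq g-2$ has remained open.

\paragraph{Main theorem.}
We prove Conjecture \ref{conjecture:bbm}, and more generally compute the dimension of every partial Torelli group.
For a subgroup $W \subset H$, the restriction of $\omega$ to $W$ has even rank, which we denote by $2\rho(W)$.

\begin{maintheorem}
\label{maintheorem:vcd}
For $g \geq 2$ and every subgroup $W \subset H$, we have
\[\vcd(\cI_g(W)) = 4g-5-\rho(W).\]
\end{maintheorem}

\begin{remark}
It follows that a subgroup of $\Mod_g$ whose vcd is $4g-5$ cannot fix two homology classes with nonzero
intersection number.  On the other hand, one can fix a whole Lagrangian without lowering the vcd.
\end{remark}

\begin{remark}
Taking $W=H$, we get a new proof that $\cd(\cI_g) = 3g-5$.  The proof in \cite{BBM} lets $\cI_g$ act on a contractible
complex, the complex of cycles, and bounds the dimension of each cell plus the cohomological dimension of its
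stabilizer.  For partial Torelli groups this sum can be too large (see Remark \ref{remark:toobig}).  We use the
contractibility of their complex, but none of their estimates for stabilizers.
\end{remark}

\paragraph{Punctures and boundary.}
Let $\Mod_{g,n}^b$ be the pure mapping class group of a genus $g$ surface with $n$ punctures and $b$ boundary
components.  Filling these in gives a surjection $\Mod_{g,n}^b \rightarrow \Mod_g$.  Let $\cI_{g,n}^b(W)$ be the
preimage of $\cI_g(W)$.

\begin{maintheorem}
\label{maintheorem:punctures}
For $g \geq 2$ and $n+b \geq 1$ and every subgroup $W \subset H$, we have
\[\vcd(\cI_{g,n}^b(W)) = 4g-4+n+2b-\rho(W).\]
\end{maintheorem}

\paragraph{Related methods.}
To produce cohomology of congruence subgroups of $\Mod_g$ in degree $4g-5$, Fullarton--Putman \cite{FullartonPutman}
replace a system of arcs by the flags of subspaces spanned by the homology classes of its subsystems.  This carries
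their problem to a Tits building, where it becomes linear algebra.  We apply a similar construction to the complex of
cycles, this time to prove that cohomology vanishes.

We also use the Dehn twists about the curves of a cell, which generate an abelian normal subgroup of its stabilizer.
Twists that centralize cell stabilizers play a related role in Gaifullin's proof that transvections act unipotently on
the low-degree homology of $\cI_g$ \cite{GaifullinFinite}.  Finally, our argument is modeled on the classical principle
that passing to the kernel of a surjection to $\Z^r$ lowers cohomological dimension by $r$ if the kernel has good
finiteness properties (see \cite[\S 5]{Bieri}).  Our groups need not have such properties, and the twists
substitute for them.

\paragraph{Proof outline for Theorem \ref{maintheorem:vcd}.}
The upper bound is proved by induction on the rank of $W$, starting from Harer's theorem.  The inductive step has three parts.
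\begin{compactenum}
\item Twisting about the curves of a multicurve $M$ translates the inclusion $W \hookrightarrow H$ along a subspace $E$
of $\Hom(W,H \otimes \R)$.  Sending $M$ to $E$ maps the complex of cycles to a Tits building.  We show that every flag
$E_0 \subsetneq \cdots \subsetneq E_n$ in the image satisfies $\dim(E_n) \geq j+n$, where $j \geq 1$ is the corank in $W$
of the common kernel of $E_n$.
\item We build a cochain complex on the building whose coefficients are locally finite chains on translates of the
subspaces $E$.  Using the twists, we show that the cohomology we want to bound injects into the equivariant cohomology of
this complex.
\item We count dimensions.  The stabilizer of a translate of $E_n$ fixes a copy of a corank $j$ subgroup of $W$, so by induction
its dimension exceeds $4g-5-\rho(W)$ by at most $j$.  The flag adds $n$ to the degree, and the locally finite chains
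subtract $\dim(E_n)$.  By the first part, the net change is at most $0$.
\end{compactenum}

\paragraph{Outline.}
In \S \ref{section:lower}, we prove the lower bound and reduce both main theorems to an upper bound for a torsion-free
group.  The three parts above are carried out in \S \ref{section:building}, \S \ref{section:cochains}, and
\S \ref{section:count}.

\section{Level structures and the lower bound}
\label{section:lower}

This section reduces Theorems \ref{maintheorem:vcd} and \ref{maintheorem:punctures} to
Theorem \ref{maintheoremprime:vcd} below.

Let $\Mod_g(3)$ be the kernel of the action of $\Mod_g$ on $H/3H$.  It is torsion-free \cite[Chapter 6]{FarbMargalit},
so Harer's theorem says that $\cd(\Mod_g(3)) = 4g-5$.  For a subgroup $W \subset H$, set
\[\Gamma(W) = \cI_g(W) \cap \Mod_g(3).\]
We thus have $\vcd(\cI_g(W)) = \cd(\Gamma(W))$.  We write $[c]$ for the homology class of an oriented simple closed curve
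$c$, and we choose the handedness of the Dehn twist $T_c$ so that
\begin{equation}
\label{eqn:transvection}
T_c(v) = v + \omega(v,[c])\,[c] \quad \quad (v \in H).
\end{equation}
In particular, $T_c^3 \in \Mod_g(3)$.

The next lemma is Mess's construction \cite{Mess} (see also \cite{BBM}), and we claim no novelty for it.  We use the
theorem of Bieri--Eckmann \cite{BieriEckmann} that an extension of a duality group of dimension $d$ by a duality group
of dimension $d'$ is a duality group of dimension $d+d'$, and hence has cohomological dimension $d+d'$.

\begin{lemma}
\label{lemma:mess}
The group $\Gamma(W)$ contains a duality group of dimension $4g-5-\rho(W)$.
\end{lemma}
\begin{proof}
Set $k = \rho(W)$.  Write $W \otimes \Q = W_0 \oplus R$, where $R$ is the radical of $\omega$ on $W \otimes \Q$ and $W_0$
is nondegenerate of dimension $2k$.  Enlarge $R$ to a Lagrangian $L$ of $W_0^{\perp}$.  Then $L \cap H$ is an isotropic direct
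summand of $H$ of rank $g-k$ that is orthogonal to $W$.  A basis for it extends to a symplectic basis for $H$.  We can
therefore write $\Sigma_g$ as a connected sum of $g$ tori and choose a nonseparating curve $\alpha_i$ in the
$i^{\text{th}}$ torus such that $[\alpha_i] \in L$ for $i>k$.  Let $Z_i = \langle T_{\alpha_i}^3 \rangle$ for $i>k$ and
$Z_i = 1$ for $i \leq k$.

Let $\Sigma_h$ be the connected sum of the first $h$ tori and let $\Sigma_h^1$ be the complement of an open disc in it,
regarded as a subsurface of $\Sigma_{h+1}$.  Let $P_1 \subset \Mod(\Sigma_1^1)$ be the product of $Z_1$ and the group
generated by the boundary twist.  For $2 \leq h \leq g$, the map $\Mod(\Sigma_{h-1}^1) \rightarrow \Mod_h$ is injective.
Define $Q_h = P_{h-1} \times Z_h \subset \Mod_h$, and let $P_h$ be the preimage of $Q_h$ in $\Mod(\Sigma_h^1)$.  By the
Birman exact sequence, the kernel of $P_h \rightarrow Q_h$ is the fundamental group of the unit tangent bundle of
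$\Sigma_h$.  This is a duality group of dimension $3$ that acts trivially on homology.

It follows that $Q_g$ is a duality group of dimension $1+3(g-2)+(g-k) = 4g-5-k$.  Each of its elements acts on $H$ like
an element of $Z_1 \times \cdots \times Z_g$, so $Q_g \subset \Gamma(W)$ by \eqref{eqn:transvection}.
\end{proof}

The rest of the paper is devoted to the following.

\begin{maintheoremprime}
\label{maintheoremprime:vcd}
For $g \geq 2$ and every subgroup $W \subset H$, we have $\cd(\Gamma(W)) \leq 4g-5-\rho(W)$.
\end{maintheoremprime}

\begin{proof}[Proof of Theorems \ref{maintheorem:vcd} and \ref{maintheorem:punctures}, assuming Theorem \ref{maintheoremprime:vcd}]
Theorem \ref{maintheorem:vcd} is the combination of Theorem \ref{maintheoremprime:vcd} and Lemma \ref{lemma:mess}.
For Theorem \ref{maintheorem:punctures}, the Birman exact sequences show that the kernel of
$\Mod_{g,n}^b \rightarrow \Mod_g$ is an iterated extension of $\pi_1(\Sigma_g)$, of $n+b-1$ finitely generated nonabelian free groups,
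and of $\Z^b$.  It is thus a duality group of dimension $n+2b+1$.  Since cohomological dimension is subadditive in
extensions, the preimage of $\Gamma(W)$ has cohomological dimension at most $4g-4+n+2b-\rho(W)$.  It contains a duality
group of this dimension, namely the preimage of the group from Lemma \ref{lemma:mess}.
\end{proof}

\section{Mapping the complex of cycles to a building}
\label{section:building}

In this section, we construct the map to the building and find a constraint on its image.

\paragraph{Setup.}
The following notation is in force in \S \ref{section:building} and \S \ref{section:cochains}.  Let $W$ be a direct summand
of $H$ with $\rho(W) \geq 1$.  Choose a primitive element $x \in W$ that is not orthogonal to $W$, and set
$G = \Gamma(\langle x \rangle)$.  The group $G$ acts by postcomposition on the lattice $\Hom(W,H)$ and on the real vector
space $\Hom(W,H \otimes \R)$.  Let
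\[\Omega \subset \Hom(W,H)\]
be the $G$-orbit of the inclusion $W \hookrightarrow H$.  The stabilizer of the inclusion is $\Gamma(W)$.  Each
$f \in \Omega$ is the restriction of a symplectic automorphism of $H$ that fixes $x$, so
\begin{equation}
\label{eqn:pairx}
\omega(f(w),x) = \omega(w,x) \quad \quad (f \in \Omega,\ w \in W).
\end{equation}

\paragraph{Cycles.}
An {\em oriented multicurve} is the isotopy class of a nonempty set of disjoint oriented essential simple closed curves
on $\Sigma_g$, no two of which are isotopic as unoriented curves.  Let $\cM$ be the set of oriented multicurves $M$
satisfying the following two conditions.
\begin{compactenum}[(M1)]
\item No nontrivial linear combination of the $[c]$ for $c \in M$ with nonnegative coefficients is zero.
\item There are real numbers $h_c > 0$ such that $x = \sum_{c \in M} h_c [c]$.
\end{compactenum}
For $M \in \cM$, the set of $(h_c) \in \R_{\geq 0}^M$ with $x = \sum h_c [c]$ is a compact convex polytope.  Its faces
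correspond to the $M' \in \cM$ with $M' \subset M$.  These polytopes are the cells of the {\em complex of cycles}.  We
work with its barycentric subdivision $\cB$, whose $n$-simplices are the chains
\[M_0 \subsetneq M_1 \subsetneq \cdots \subsetneq M_n\]
in $\cM$.  This is a finite-dimensional complex, and $G$ acts on it since $G$ fixes $x$.

\begin{theorem}[{\cite[Theorem E]{BBM}}]
\label{theorem:contractible}
The complex $\cB$ is contractible.
\end{theorem}

\begin{remark}
Our description of the cells follows \cite{GaifullinInfinite} and \cite[\S 2.3]{Spiridonov}.  There (M2) is replaced by the
equivalent condition that every curve of $M$ occurs in some vertex of the polytope.  See \cite{HatcherMargalit} for a short
proof of Theorem \ref{theorem:contractible}.
\end{remark}

\begin{remark}
\label{remark:toobig}
Form a trivalent graph by arranging $g-1$ bigons in a circle and joining consecutive ones by single edges, with all edges
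directed around the circle.  This is dual to an oriented pants decomposition $M$.  Let $x$ be the common class of the curves
dual to the single edges.  Then $M$ gives a cell of dimension $2g-3$.  The same is true if we join the two outer vertices of
a chain of $g-2$ bigons to one side of a further bigon, in place of that side's edge, and close up that further bigon
by a single edge of class $x$.  In this second graph there is a directed cycle of length $2$.  It gives a curve $y$ with
$\omega(x,[y]) = \pm 1$ that misses $3g-5$ of the pants curves.  For $W = \langle x,[y] \rangle$, the dimension of the cell plus
the cohomological dimension of its stabilizer in $\Gamma(W)$ is therefore at least $5g-8$.  This exceeds $4g-6$ for $g \geq 3$.
\end{remark}

Condition (M1) implies that the curves of $M \in \cM$ are nonseparating, so their classes are primitive.  It also prevents two
of them from having opposite classes.  Therefore,
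\begin{equation}
\label{eqn:proportional}
\text{if $c,c' \in M$ and $[c]$ is a real multiple of $[c']$, then $[c]=[c']$.}
\end{equation}

\paragraph{Twisting.}
For $f \in \Omega$ and an oriented curve $c$, define $\tau(f,c) \in \Hom(W,H)$ by
\[\tau(f,c)(w) = \omega(f(w),[c])\,[c].\]
For $M \in \cM$, let $E(f,M) \subset \Hom(W,H \otimes \R)$ be the real span of the $\tau(f,c)$ with $c \in M$, and let
$\Lambda(f,M)$ be the integral span of the $3\tau(f,c)$.  Thus $\Lambda(f,M)$ is a lattice in $E(f,M)$.  These
constructions are $G$-equivariant.  Finally, let $U_M$ be the abelian group generated by the $T_c^3$ with $c \in M$.

\begin{lemma}
\label{lemma:twist}
Let $M \in \cM$ and $f \in \Omega$.  Then $U_M \subset G$, and the following hold.
\begin{compactenum}
\item The group $U_M$ acts on the affine space $f+E(f,M)$ by translations, and the translations that occur are exactly the
elements of $\Lambda(f,M)$.  In particular, $f + \Lambda(f,M) \subset \Omega$.
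\item For $f' \in f+\Lambda(f,M)$ and $c \in M$, we have $\tau(f',c) = \tau(f,c)$.
\end{compactenum}
\end{lemma}
\begin{proof}
The classes of the curves of $M$ span an isotropic subspace of $H \otimes \R$, which $U_M$ fixes pointwise.  This subspace
contains $x$, so $U_M \subset G$.  It also contains the image of every $e \in E(f,M)$.  This gives the second
conclusion.  Together with \eqref{eqn:transvection}, it also shows that
\[\Big(\prod_{c \in M} T_c^{3 n_c}\Big) \circ (f+e) = f+e+\sum_{c \in M} 3 n_c\, \tau(f,c) \quad \quad (n_c \in \Z),\]
which gives the first.
\end{proof}

\paragraph{The building.}
A subspace of $\Hom(W,H \otimes \R)$ is {\em rational} if it is spanned by elements of $\Hom(W,H)$.  The flags of nonzero
proper rational subspaces are the simplices of the Tits building of $\Hom(W,H \otimes \Q)$.  For a rational subspace $E$, define
\[\ker(E) = \bigcap_{e \in E} \ker(e) \subset W \quad \text{and} \quad j(E) = \rk(W) - \rk(\ker(E)).\]
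If $E \neq 0$, then $j(E) \geq 1$.  The {\em excess} of $E$ is
\[\ex(E) = \dim(E) - j(E).\]
Let $\cT$ be the subcomplex of the building consisting of the flags $E_0 \subsetneq \cdots \subsetneq E_n$ such that
\[0 \leq \ex(E_0) < \ex(E_1) < \cdots < \ex(E_n).\]
The group $G$ preserves $\cT$, and every $n$-simplex of $\cT$ satisfies
\begin{equation}
\label{eqn:excess}
\dim(E_n) \geq j(E_n)+n.
\end{equation}

\paragraph{The map.}
For $f \in \Omega$, we define $\psi_f(M) = E(f,M)$.  This is the analogue for cycles of the map that Fullarton--Putman
\cite{FullartonPutman} define for arcs: a subsystem of curves goes to the span of the corresponding vectors.  The main result
of this section says that it gives a simplicial map $\psi_f\colon \cB \rightarrow \cT$.

\begin{proposition}
\label{proposition:excess}
Let $f \in \Omega$ and $M \in \cM$, and set $E = E(f,M)$.
\begin{compactenum}
\item The subspace $E$ is nonzero and proper, and $\ex(E) \geq 0$.
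\item Let $M' \in \cM$ satisfy $M' \subset M$, and set $E' = E(f,M')$.  If $E' \neq E$, then $\ex(E') < \ex(E)$.
\end{compactenum}
\end{proposition}
\begin{proof}
For $c \in M$, define $\phi_c\colon W \rightarrow \Z$ by $\phi_c(w) = \omega(f(w),[c])$.  We thus have
$\tau(f,c) = \phi_c \otimes [c]$.  Since $[c] \neq 0$, the group $\ker(E)$ is the common kernel of the $\phi_c$, so $j(E)$ is
the dimension of their span.  Write $x = \sum_{c \in M} h_c [c]$ with $h_c>0$.  By \eqref{eqn:pairx}, we have
\begin{equation}
\label{eqn:relation}
\sum_{c \in M} h_c \phi_c(w) = \omega(w,x) \quad \quad (w \in W).
\end{equation}

By our choice of $x$, some $\phi_c$ is therefore nonzero, so $E \neq 0$.  The images of the elements of $E$ all lie in one
isotropic subspace, so $E$ is proper.  If some of the $\phi_c$ are linearly independent, then so are the corresponding
$\phi_c \otimes [c]$.  Hence $\dim(E) \geq j(E)$, and the first conclusion is proved.

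For the second, set $s = j(E)-j(E')$.  We must show that $\dim(E)-\dim(E') \geq s+1$.  This is clear if $s=0$, so assume
that $s \geq 1$.  Let $\overline{\phi}_c$ be the restriction of $\phi_c$ to $\ker(E')$.  The common kernel of the
$\overline{\phi}_c$ is $\ker(E)$, so they span a space of dimension $s$.  Choose $c_1,\ldots,c_s \in M$ such that the
$\overline{\phi}_{c_i}$ are a basis for it.  Restriction to $\ker(E')$ kills $E'$, so it suffices to show that the elements
$\overline{\phi}_c \otimes [c]$ span a space of dimension at least $s+1$.

Suppose that they do not.  The $s$ linearly independent elements $\overline{\phi}_{c_i} \otimes [c_i]$ are then a basis for
their span.  Consider $c \in M$ with $\overline{\phi}_c \neq 0$, and write
\[\overline{\phi}_c = \sum_{i=1}^s a_i \overline{\phi}_{c_i} \quad \text{and} \quad
\overline{\phi}_c \otimes [c] = \sum_{i=1}^s b_i \overline{\phi}_{c_i} \otimes [c_i].\]
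Comparing these, we get $a_i [c] = b_i [c_i]$ for all $i$.  Some $a_i$ is nonzero, and for this $i$ we deduce from
\eqref{eqn:proportional} that $[c]=[c_i]$ and hence that $\overline{\phi}_c = \overline{\phi}_{c_i}$.  Thus every nonzero
$\overline{\phi}_c$ is one of our basis elements.  Since the $h_c$ are positive and $s \geq 1$, it follows that
\[\sum_{c \in M} h_c \overline{\phi}_c \neq 0.\]
By \eqref{eqn:relation}, this says that $\omega(-,x)$ does not vanish on $\ker(E')$.  However, \eqref{eqn:relation} applied to
$M'$ expresses $\omega(-,x)$ on $W$ as a combination of the $\phi_c$ with $c \in M'$, and these all vanish on $\ker(E')$.
This is a contradiction.
\end{proof}

\begin{remark}
The simplest example has $g=2$ and $W=H$, with $M' = \{c\}$ and $M = \{a,b,c\}$, where $x = [c] = [a]+[b]$.  We cannot add
$a$ to $M'$ without also adding $b$.  As we pass from $M'$ to $M$, the number $j$ goes from $1$ to $2$, while the dimension
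goes from $1$ to $3$.
\end{remark}

\section{Detecting cohomology on the building}
\label{section:cochains}

This section shows that the cohomology of $\Gamma(W)$ injects into the equivariant cohomology of a complex attached to
$\cT$.  After some homological preliminaries in \S \ref{section:prelim}, we construct this complex in
\S \ref{section:systems} and prove the injectivity in \S \ref{section:injection}.  Two lemmas used there are proved afterwards,
in \S \ref{section:pullback} and \S \ref{section:twisting}.

\subsection{Hypercohomology and locally finite chains}
\label{section:prelim}

\paragraph{Hypercohomology.}
Since $\cd(G)$ is finite, there is a projective resolution $P_{\bullet}$ of $\Z$ over $\Z[G]$ of finite length.  For a
subgroup $Q \subset G$ and a cochain complex $D$ of $Q$-modules, let $\bH^i(Q;D)$ be the cohomology of the total complex of
$\Hom_Q(P_{\bullet},D)$.  As $P_{\bullet}$ has finite length, we do not need to assume that $D$ is bounded.  A chain complex is
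regarded as a cochain complex by negating degrees.  We will use the following standard facts; see \cite{Brown}.
\begin{compactenum}[(H1)]
\item Short exact sequences of complexes induce long exact sequences, and quasi-isomorphisms induce isomorphisms.  If the only
cohomology module of $D$ is $N$, in degree $-r$, then $\bH^i(Q;D) \cong \HH^{i+r}(Q;N)$.
\item Let $S$ be a $Q$-set and let $D = \prod_{a \in S} D_a$, where $\gamma \in Q$ takes $D_a$ to $D_{\gamma a}$.  Then
$\bH^i(Q;D)$ is naturally the product of the $\bH^i(Q_a;D_a)$, where $a$ ranges over orbit representatives and $Q_a$ is the
stabilizer of $a$.  This is Shapiro's lemma.
\item Let $Q'$ be a normal subgroup of $Q$, and consider a map between complexes of $Q$-modules that each have cohomology in
only finitely many degrees.  If it induces an isomorphism on $\bH^{\ast}(Q';-)$, then it induces an isomorphism on
$\bH^{\ast}(Q;-)$.  This is the Hochschild--Serre spectral sequence applied to the mapping cone.
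\end{compactenum}

\paragraph{Locally finite chains.}
Let $A$ be a real affine space of dimension $r$ and let $N$ be an abelian group.  Let $\CC_b^{\lf}(A;N)$ be the group of
possibly infinite $N$-linear combinations of singular $b$-simplices in $A$ such that each compact set meets only finitely
many simplices with nonzero coefficient.  These form a chain complex.  It is the inverse limit of the complexes
$\CC_{\bullet}(A,A \setminus K;N)$ as $K$ runs through an exhaustion of $A$ by closed balls.  The maps in this tower are
surjective quasi-isomorphisms, so an orientation of $A$ gives isomorphisms
\begin{equation}
\label{eqn:lf}
\HH_b(\CC_{\bullet}^{\lf}(A;N)) \cong
\begin{cases} N & \text{if $b=r$},\\ 0 & \text{otherwise.} \end{cases}
\end{equation}
For a locally finite ordered triangulation of $A$, the possibly infinite simplicial chains form a quasi-isomorphic subcomplex.
If $A'$ is an affine subspace of $A$, then we regard $\CC_{\bullet}^{\lf}(A';N)$ as a subcomplex of $\CC_{\bullet}^{\lf}(A;N)$.
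For $f \in A$ and $v \in N$, we write $v \cdot \langle f \rangle$ for the point $f$ with coefficient $v$.

\subsection{Lattice systems}
\label{section:systems}

\paragraph{Coefficients.}
Fix a $\Z[\Gamma(W)]$-module $V$.  The induced $G$-module is a direct sum $\bigoplus_{f \in \Omega} V_f$, where $\gamma \in G$
takes $V_f$ to $V_{\gamma f}$ and the summand indexed by the inclusion is $V$.  The group $G$ also acts on
\[\hV = \prod_{f \in \Omega} V_f,\]
and (H2) gives $\HH^i(G;\hV) \cong \HH^i(\Gamma(W);V)$.

\begin{definition}
Let $X$ be a finite-dimensional ordered simplicial complex on which $G$ acts, preserving the order of the vertices of each
simplex.  A {\em lattice system} on $X$ assigns a subgroup $\Lambda(f,\sigma) \subset \Hom(W,H)$ to each $f \in \Omega$ and each
simplex $\sigma$ of $X$, subject to the following conditions.
\begin{compactenum}[(L1)]
\item For $\gamma \in G$, we have $\Lambda(\gamma f,\gamma \sigma) = \gamma \Lambda(f,\sigma)$.
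\item If $\sigma'$ is a face of $\sigma$, then $\Lambda(f,\sigma') \subset \Lambda(f,\sigma)$.
\item If $f' \in \Omega$ lies in $f+\Lambda(f,\sigma)$, then $\Lambda(f',\sigma') = \Lambda(f,\sigma')$ for every face $\sigma'$
of $\sigma$, including $\sigma$ itself.
\end{compactenum}
\end{definition}

We need two examples.
\begin{compactitem}
\item For a simplex $\sigma = (M_0 \subsetneq \cdots \subsetneq M_n)$ of $\cB$, let $\Lambda(f,\sigma) = \Lambda(f,M_n)$.
Condition (L3) follows from the second conclusion of Lemma \ref{lemma:twist}.
\item For a simplex $\sigma = (E_0 \subsetneq \cdots \subsetneq E_n)$ of $\cT$, let $\Lambda(f,\sigma) = E_n \cap \Hom(W,H)$.
This does not depend on $f$.
\end{compactitem}

\paragraph{Packets.}
Given a lattice system on $X$, let $A(f,\sigma)$ be the real affine subspace of $\Hom(W,H \otimes \R)$ spanned by
$f+\Lambda(f,\sigma)$.  The {\em packet} of $(f,\sigma)$ is the set
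\[\fp = \{(f',\sigma) \mid f' \in \Omega \cap (f+\Lambda(f,\sigma))\}.\]
We call it an {\em $n$-packet} if $\sigma$ is an $n$-simplex.  By (L3), the packets partition the set of all pairs, and
$A(f,\sigma)$ depends only on the packet $\fp$.  We denote it by $A_{\fp}$.  By (L1), the group $G$ permutes the packets.  Set
\[V_{\fp} = \bigoplus_{(f,\sigma) \in \fp} V_f.\]

\paragraph{The complex.}
Define
\begin{equation}
\label{eqn:defined}
D^n_b(X) = \prod_{\text{$n$-packets $\fp$}} \CC_b^{\lf}(A_{\fp};V_{\fp}).
\end{equation}
Explicitly, an element $z$ of this group consists of a chain $z(f,\sigma) \in \CC_b^{\lf}(A(f,\sigma);V_f)$ for each
$f \in \Omega$ and each $n$-simplex $\sigma$, subject to the following condition.
\begin{compactitem}
\item[$(\dagger)$] For each $n$-packet $\fp$ and each compact set $K \subset A_{\fp}$, there are only finitely many
$(f,\sigma) \in \fp$ such that $z(f,\sigma)$ involves a singular simplex that meets $K$.
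\end{compactitem}
The group $G$ acts on $D^n_b(X)$ through its actions on $\Omega$, on $X$, on $\Hom(W,H \otimes \R)$, and on the $V_f$.  The
singular boundary gives an equivariant map $\partial\colon D^n_b(X) \rightarrow D^n_{b-1}(X)$.  For $z \in D^{n-1}_b(X)$ and an
$n$-simplex $\sigma$ with faces $d_0 \sigma,\ldots,d_n \sigma$, define
\[(\delta z)(f,\sigma) = \sum_{i=0}^n (-1)^i z(f,d_i \sigma).\]
This makes sense since (L2) gives $A(f,d_i \sigma) \subset A(f,\sigma)$.

\begin{lemma}
\label{lemma:coboundary}
If $z$ satisfies $(\dagger)$, then so does $\delta z$.
\end{lemma}
\begin{proof}
Let $\fp$ be the packet of $(f,\sigma)$, let $K \subset A_{\fp}$ be compact, and let $\sigma' = d_i \sigma$.  It is enough to
show that $z(f',\sigma')$ involves a simplex meeting $K$ for only finitely many $(f',\sigma) \in \fp$.

Set $\Lambda = \Lambda(f,\sigma)$ and $\Lambda' = \Lambda(f,\sigma')$, and let $E$ and $E'$ be their real spans.  For
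$(f',\sigma) \in \fp$, condition (L3) shows that $A(f',\sigma') = f'+E'$ and that the packet of $(f',\sigma')$ depends only on the
coset $f'+\Lambda'$.  Since $\Lambda' \subset \Lambda$ are lattices in $E' \subset E$, the map
$\Lambda/\Lambda' \rightarrow E/E'$ has finite kernel and discrete image.  Hence there are only finitely many cosets
$f'+\Lambda'$ in $f+\Lambda$ such that $f'+E'$ meets $K$.  The pairs $(f',\sigma')$ in question thus lie in finitely many packets.
By $(\dagger)$, each of these packets contains only finitely many of them.
\end{proof}

We have $\delta^2 = 0$ and $\delta \partial = \partial \delta$.  Let $D(X)$ be the total complex, in which $D^n_b(X)$ has degree
$n-b$ and the differential is $\delta+(-1)^n \partial$.  Filtering by $n$ gives a finite filtration of $D(X)$.  Its quotients are
the complexes $D^n_{\bullet}(X)$, with degrees raised by $n$.

Finally, for $v = (v_f) \in \hV$ and a vertex $\sigma$ of $X$, define
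\[\eta_X(v)(f,\sigma) = v_f \cdot \langle f \rangle.\]
This satisfies $(\dagger)$ since $\Omega$ lies in a lattice, and it is killed by $\delta$ and $\partial$.  We thus get a map of
complexes of $G$-modules $\eta_X\colon \hV \rightarrow D(X)$, where $\hV$ is placed in degree $0$.

\subsection{The injection}
\label{section:injection}

The main result of \S \ref{section:cochains} is as follows.

\begin{theorem}
\label{theorem:injection}
For all $i$, the map $\eta_{\cT}$ induces an injection
\[\HH^i(\Gamma(W);V) \cong \HH^i(G;\hV) \longrightarrow \bH^i(G;D(\cT)).\]
\end{theorem}

It rests on two lemmas.  The first says that cochains can be pulled back along the maps $\psi_f$.

\begin{lemma}
\label{lemma:pullback}
There is a map of complexes of $G$-modules $\psi^{\ast}\colon D(\cT) \rightarrow D(\cB)$ such that
$\psi^{\ast} \circ \eta_{\cT} = \eta_{\cB}$.
\end{lemma}

\noindent
The second says that on the complex of cycles our construction loses no information.

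\begin{lemma}
\label{lemma:twisting}
The map $\eta_{\cB}$ induces an isomorphism $\HH^i(G;\hV) \cong \bH^i(G;D(\cB))$ for all $i$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{theorem:injection}]
By Lemma \ref{lemma:pullback}, the isomorphism of Lemma \ref{lemma:twisting} factors through the map induced by $\eta_{\cT}$.
\end{proof}

\subsection{Pulling back: the proof of Lemma \ref{lemma:pullback}}
\label{section:pullback}

\begin{proof}[Proof of Lemma \ref{lemma:pullback}]
Let $f \in \Omega$ and let $\sigma = (M_0 \subsetneq \cdots \subsetneq M_n)$ be a simplex of $\cB$.  Set $E_i = E(f,M_i)$, so
$E_0 \subset \cdots \subset E_n$.  Call $(f,\sigma)$ {\em nondegenerate} if the $E_i$ are distinct.  In that case,
Proposition \ref{proposition:excess} says that they form an $n$-simplex $\psi_f(\sigma)$ of $\cT$, and we have
\[A(f,\sigma) = f+E_n = A(f,\psi_f(\sigma)).\]
For $z \in D^n_b(\cT)$, we can therefore define
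\[(\psi^{\ast} z)(f,\sigma) =
\begin{cases} z(f,\psi_f(\sigma)) & \text{if $(f,\sigma)$ is nondegenerate},\\ 0 & \text{otherwise.} \end{cases}\]

We check that this satisfies $(\dagger)$.  By the second conclusion of Lemma \ref{lemma:twist}, the $E_i$ do not change when
$(f,\sigma)$ is replaced by another pair $(f',\sigma)$ in its packet $\fp$.  If $(f,\sigma)$ is degenerate, then $\psi^{\ast} z$
thus vanishes on $\fp$.  Otherwise, since $\Lambda(f,M_n) \subset E_n \cap \Hom(W,H)$, the map
$(f',\sigma) \mapsto (f',\psi_{f'}(\sigma))$ embeds $\fp$ into a single packet for $\cT$ with the same affine space.  Condition
$(\dagger)$ for $\psi^{\ast} z$ on $\fp$ then follows from $(\dagger)$ for $z$.

The map $\psi^{\ast}$ is $G$-equivariant and commutes with $\partial$.  To see that it commutes with $\delta$, we evaluate at
$(f,\sigma)$.  If this pair is nondegenerate, then so is each $(f,d_i \sigma)$, and $\psi_f(d_i \sigma) = d_i \psi_f(\sigma)$.
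Hence $\delta \psi^{\ast} z$ and $\psi^{\ast} \delta z$ agree at $(f,\sigma)$.  If instead $E_i = E_{i+1}$ for some $i$, then
$(f,d_m \sigma)$ is degenerate for $m \neq i,i+1$.  The faces $d_i \sigma$ and $d_{i+1} \sigma$ give the same sequence of
subspaces, so their contributions cancel.  Both sides thus vanish at $(f,\sigma)$.

Finally, $(f,\sigma)$ is nondegenerate whenever $\sigma$ is a vertex, so $\psi^{\ast} \circ \eta_{\cT} = \eta_{\cB}$.
\end{proof}

\subsection{Using the twists: the proof of Lemma \ref{lemma:twisting}}
\label{section:twisting}

\begin{proof}[Proof of Lemma \ref{lemma:twisting}]
We must show that $\eta_{\cB}\colon \hV \rightarrow D(\cB)$ induces an isomorphism on $\bH^{\ast}(G;-)$.  For a packet $\fp$ of
$\cB$, let $G_{\fp}$ be its stabilizer and let $\hV_{\fp} = \prod_{(f,\sigma) \in \fp} V_f$.  There is a map of complexes of
$G_{\fp}$-modules
\[\eta_{\fp}\colon \hV_{\fp} \longrightarrow \CC_{\bullet}^{\lf}(A_{\fp};V_{\fp}), \quad \quad
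(v_f) \longmapsto \sum_{(f,\sigma) \in \fp} v_f \cdot \langle f \rangle.\]
The proof has two steps.

\begin{step}
\label{step:packet}
The map $\eta_{\fp}$ induces an isomorphism on $\bH^{\ast}(G_{\fp};-)$.
\end{step}

Choose $(f,\sigma) \in \fp$.  Let $M$ be the largest multicurve of $\sigma$ and set $\Lambda = \Lambda(f,M)$.  The group $U_M$ fixes
every oriented curve of $M$, so it fixes $\sigma$.  By Lemma \ref{lemma:twist}, we have $\fp = (f+\Lambda) \times \{\sigma\}$ and
$U_M \subset G_{\fp}$.  Since $G_{\fp}$ preserves $M$, it normalizes $U_M$.

The action of $U_M$ on $A_{\fp}$ gives a surjection from $U_M$ to the free abelian group $\Lambda$.  Choose a splitting, and use it
to regard $\Lambda$ as a subgroup of the abelian group $U_M$.  We then have
$\Lambda \trianglelefteq U_M \trianglelefteq G_{\fp}$.  Applying (H3) twice, we see that it is enough to show that $\eta_{\fp}$
induces an isomorphism on $\bH^{\ast}(\Lambda;-)$.

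The group $\Lambda$ acts on $A_{\fp}$ as a cocompact lattice of translations.  Choose a $\Lambda$-invariant ordered triangulation of
$A_{\fp}$ with vertex set $f+\Lambda$.  Let $S_{\bullet}$ be its complex of possibly infinite simplicial chains with coefficients in
$V_{\fp}$.  This is a quasi-isomorphic subcomplex of $\CC_{\bullet}^{\lf}(A_{\fp};V_{\fp})$ that is preserved by $\Lambda$ and contains
the image of $\eta_{\fp}$.  By (H1), we can use it as the target of $\eta_{\fp}$.

Both $\hV_{\fp}$ and
\[S_b = \prod_{\text{$b$-simplices}} V_{\fp}\]
are products whose factors are permuted freely by $\Lambda$.  By (H2), their $\Lambda$-cohomology vanishes in positive degrees.
Since $S_{\bullet}$ is bounded, the hypercohomology of both sides is therefore computed by taking $\Lambda$-invariants.

An invariant element of $\hV_{\fp}$ is determined by its component in $V_f$, which is arbitrary.  Thus $\hV_{\fp}^{\Lambda} \cong V_f$.
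An element of $S_b$ is a family of possibly infinite simplicial chains $z_{\lambda}$ with coefficients in $V_{f+\lambda}$, indexed by
$\lambda \in \Lambda$, such that each simplex occurs in only finitely many of the $z_{\lambda}$.  It is invariant exactly when
$z_{\lambda} = \lambda \cdot z_0$ for all $\lambda$.  The finiteness condition then says that $z_0$ involves only finitely many simplices
from each $\Lambda$-orbit.  There are finitely many orbits, so this means that $z_0$ is a finite chain.  We conclude that
$S_{\bullet}^{\Lambda}$ is the ordinary simplicial chain complex of $A_{\fp}$ with coefficients in $V_f$.

Under these identifications, $\eta_{\fp}$ takes $v \in V_f$ to $v \cdot \langle f \rangle$.  This is a quasi-isomorphism because
$A_{\fp}$ is contractible, which completes Step \ref{step:packet}.

\begin{step}
The map $\eta_{\cB}$ induces an isomorphism on $\bH^{\ast}(G;-)$.
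\end{step}

Let $C$ be the product over $f \in \Omega$ of the simplicial cochain complexes $\CC^{\bullet}(\cB;V_f)$.  Thus $C^n$ is the product of
the $\hV_{\fp}$ over all $n$-packets $\fp$.  The maps $\eta_{\fp}$ assemble to maps $C^n \rightarrow D^n_{\bullet}(\cB)$.  These commute
with the coboundaries, so they give a map of complexes of $G$-modules $C \rightarrow D(\cB)$.  The map $\eta_{\cB}$ is the composition
\[\hV \longrightarrow C \longrightarrow D(\cB),\]
where the first arrow is the inclusion of the constant $0$-cochains.

The first arrow is a quasi-isomorphism by Theorem \ref{theorem:contractible}.  By (H2) and Step \ref{step:packet}, each map
$C^n \rightarrow D^n_{\bullet}(\cB)$ induces an isomorphism on $\bH^{\ast}(G;-)$.  The filtrations by $n$ are finite, so the five lemma
shows that the second arrow does as well.
\end{proof}

\section{Counting dimensions}
\label{section:count}

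We now prove Theorem \ref{maintheoremprime:vcd}, which asserts that $\cd(\Gamma(W)) \leq 4g-5-\rho(W)$ for all subgroups
$W \subset H$.  We need one more piece of linear algebra.

\begin{lemma}
\label{lemma:corank}
Let $W' \subset W$ be subgroups of $H$ with $\rk(W)-\rk(W') = j$.  Then $\rho(W') \geq \rho(W)-j$.
\end{lemma}
\begin{proof}
Extend a basis for $W' \otimes \Q$ to one for $W \otimes \Q$.  The matrix of $\omega$ on $W' \otimes \Q$ is obtained from its matrix on
$W \otimes \Q$ by deleting $j$ rows and $j$ columns.  This lowers the rank by at most $2j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheoremprime:vcd}]
We argue by induction on $\rk(W)$.  If $\rho(W)=0$, then the theorem holds since $\Gamma(W) \subset \Mod_g(3)$ and
$\cd(\Mod_g(3)) = 4g-5$.  This includes the base case $W=0$.

Assume now that $\rho(W) \geq 1$ and that the theorem holds for all subgroups of smaller rank.  Replacing $W$ by
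$(W \otimes \Q) \cap H$ does not change $\rk(W)$, $\rho(W)$, or $\Gamma(W)$.  We can thus assume that $W$ is a direct summand of $H$
and use the notation of \S \ref{section:building} and \S \ref{section:cochains}.  Set
\[m = 4g-5-\rho(W),\]
and let $V$ be an arbitrary $\Z[\Gamma(W)]$-module.  We must show that $\HH^i(\Gamma(W);V) = 0$ for $i>m$.  By
Theorem \ref{theorem:injection}, it is enough to show that $\bH^i(G;D(\cT)) = 0$ for $i>m$.  Using the finite filtration of $D(\cT)$,
this reduces to showing that
\begin{equation}
\label{eqn:goal}
\bH^{i-n}(G;D^n_{\bullet}(\cT)) = 0 \quad \quad (i>m,\ n \geq 0).
\end{equation}

By \eqref{eqn:defined} and (H2), the group in \eqref{eqn:goal} is a product of groups of the form
\[\bH^{i-n}(G_{\fp};\CC_{\bullet}^{\lf}(A_{\fp};V_{\fp})),\]
where $\fp$ is an $n$-packet for $\cT$ and $G_{\fp}$ is its stabilizer.  Fix such a packet and choose $(f,\sigma) \in \fp$.  Write
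$\sigma = (E_0 \subsetneq \cdots \subsetneq E_n)$, and set $r = \dim(E_n)$ and $j = j(E_n)$.  The affine space $A_{\fp} = f+E_n$ has
dimension $r$.  By \eqref{eqn:lf}, the complex $\CC_{\bullet}^{\lf}(A_{\fp};V_{\fp})$ has a single homology module $N$, in degree $r$.
Hence (H1) gives
\begin{equation}
\label{eqn:shift}
\bH^{i-n}(G_{\fp};\CC_{\bullet}^{\lf}(A_{\fp};V_{\fp})) \cong \HH^{i-n+r}(G_{\fp};N).
\end{equation}

We next bound $\cd(G_{\fp})$.  For $\gamma \in G_{\fp}$, we have $\gamma f - f \in E_n$, so $\gamma$ fixes every element of
$W' = f(\ker(E_n))$.  In other words, $G_{\fp} \subset \Gamma(W')$.  The map $f$ is injective and preserves $\omega$.  Since $j \geq 1$,
we deduce that $\rk(W') = \rk(W)-j < \rk(W)$, and Lemma \ref{lemma:corank} gives
$\rho(W') = \rho(\ker(E_n)) \geq \rho(W)-j$.  Our inductive hypothesis thus implies that
\[\cd(G_{\fp}) \leq \cd(\Gamma(W')) \leq 4g-5-\rho(W') \leq m+j.\]

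On the other hand, \eqref{eqn:excess} says that $r \geq j+n$.  For $i>m$, we therefore have
\[i-n+r > m+j \geq \cd(G_{\fp}),\]
so the group in \eqref{eqn:shift} vanishes.  This proves \eqref{eqn:goal}, and with it the theorem.
\end{proof}

\end{document}
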